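\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\FIN}{\mathrm{FIN}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\FU}{\mathrm{FU}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\HT}{\mathsf{HT}}
\newcommand{\EM}{\mathsf{EM}}
\newcommand{\RCA}{\mathsf{RCA}}
\newcommand{\ACA}{\mathsf{ACA}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{statement}[theorem]{Statement}
\newtheorem{question}[theorem]{Question}

\newenvironment{restated}[1]
 {\par\medskip\noindent\textbf{Main Theorem~\ref{#1}.}\ \itshape}
 {\par\medskip}

\title{Hindman's theorem codes the double jump}
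\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hindman's theorem ($\HT$) states that every finite coloring of the positive integers admits an infinite set whose finite sums all have the same color. In 1987, Blass, Hirst and Simpson built a computable coloring all of whose solutions compute~$\emptyset'$. We raise this lower bound by one jump: there is a computable 2-coloring all of whose solutions compute~$\emptyset''$. With four colors, sums of at most three terms are enough. The new bound is exact for unions of exactly four blocks, and for the colorings obtained by summing over gaps. The same argument codes $\emptyset^{(2n)}$ in the Milliken--Taylor theorem for $n$-tuples.
\end{abstract}

\section{Introduction}

This article is about the amount of information that a computable instance of Hindman's theorem~\cite{hindman} can force into its solutions. Given a set $H$ of positive integers, let $\FS(H)$ be the set of all sums of non-empty finite subsets of~$H$.

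\begin{statement}[Hindman's theorem]
$\HT$ is the statement ``For every $k \geq 1$ and every $f : \NN^+ \to k$, there is an infinite set $H \subseteq \NN^+$ such that $f$ is constant on $\FS(H)$.''
\end{statement}

Binary expansions turn this into a statement about finite sets. Let $\FIN$ be the collection of non-empty finite subsets of~$\NN$, and write $s < s'$ when $\max s < \min s'$. A \emph{block sequence} is an infinite sequence $\vec a = (a_0 < a_1 < \cdots)$ in~$\FIN$. We let $\FU^n(\vec a)$ be the set of unions of exactly $n$ of its blocks, and $\FU(\vec a) = \bigcup_{n \geq 1} \FU^n(\vec a)$.

\begin{statement}[Finite union theorem]
For every $k \geq 1$ and every $c : \FIN \to k$, there is a block sequence $\vec a$ such that $c$ is constant on $\FU(\vec a)$.
\end{statement}

An instance of such a statement \emph{codes} a set $C$ if all its solutions compute~$C$.

\subsection{$\HT$ in Reverse Mathematics}

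Blass, Hirst and Simpson~\cite{bhs} proved that some computable instance of $\HT$ codes~$\emptyset'$, and that every computable instance has a solution computable in $\emptyset^{(\omega+1)}$. Over $\RCA_0$, this places $\HT$ between $\ACA_0$ and $\ACA_0^+$. Closing this gap is one of the oldest problems in Reverse Mathematics (see Montalb\'an~\cite{montalban}).

Later work on the lower bound went in two directions. The first is to code $\emptyset'$ with short sums. Dzhafarov, Jockusch, Solomon and Westrick~\cite{djsw} did so with sums of at most three terms, and Carlucci, Ko{\l}odziejczyk, Lepore and Zdanowski~\cite{cklz} with sums of at most two. The second is to rule out simply definable solutions. Liao~\cite{liao} built a computable instance with no $\Pi^0_3$ solution, and one with no $\Delta^0_3$ solution for sums of at most three terms. Results of this second kind do not provide a set that all the solutions compute.

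On the side of upper bounds, Liu and Patey~\cite{liupatey} recently proved that an arithmetic instance of $\HT$ codes only arithmetic sets. The sets coded by computable instances therefore include the $\Delta^0_2$ sets and are all arithmetic. To our knowledge, it was open whether any of them lies outside~$\Delta^0_2$, and in particular whether $\emptyset''$ is one of them.

\subsection{$\HT$ and the double jump}

We answer this question positively. Let $\FS^{\leq 3}(H)$ be the set of sums of one, two or three distinct elements of~$H$.

\begin{maintheorem}\label{thm:main}
There is a computable $f : \NN^+ \to 2$ such that every infinite set $H$ with $f$ constant on $\FS(H)$ computes~$\emptyset''$. There is also a computable $g : \NN^+ \to 4$ such that every infinite set $H$ with $g$ constant on $\FS^{\leq 3}(H)$ computes~$\emptyset''$.
\end{maintheorem}

Our coloring has the same general shape as the ones which code $\emptyset'$ in~\cite{bhs,cklz}. A \emph{gap} of $s \in \FIN$ is an interval $(x,y]$, where $x<y$ are consecutive elements of~$s$. We call $c : \FIN \to k$ a \emph{computable gap coloring} if there is a computable $p : \NN^4 \to k$ such that
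\[
 c(s) = \sum_{(x,y] \text{ gap of } s} p(\min s, x, y, \max s) \pmod k.
\]
For these colorings, and for unions of exactly four blocks, we obtain the exact coding power.

\begin{maintheorem}\label{thm:exact}
For every set $C$, the following are equivalent.
\begin{enumerate}
\item[(1)] $C \leq_T \emptyset''$.
\item[(2)] There is a computable gap coloring $c$ such that every block sequence $\vec a$ with $c$ constant on $\FU(\vec a)$ computes~$C$.
\item[(3)] There is a computable finite coloring $c$ of $\FIN$ such that every block sequence $\vec a$ with $c$ constant on $\FU^4(\vec a)$ computes~$C$.
\end{enumerate}
\end{maintheorem}

The Milliken--Taylor theorem~\cite{milliken,taylor} extends the finite union theorem to colorings of tuples. Each additional coordinate gives two more jumps.

\begin{maintheorem}\label{thm:mt}
Fix $n \geq 1$. There is a computable 2-coloring of the $n$-tuples $s_1 < \cdots < s_n$ of elements of $\FIN$ such that every block sequence $\vec a$ for which all such tuples from $\FU(\vec a)$ have the same color computes~$\emptyset^{(2n)}$.
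\end{maintheorem}

All the proofs relativize. These theorems do not decide whether $\HT$ is provable in $\ACA_0$, since $\ACA_0$ proves the existence of each standard finite jump.

The argument has points in common with the combinatorial analysis of the Erd\H{o}s--Moser theorem by Levy Patey and Mimouni~\cite[Section~2.2]{lpm}. Both involve the equality tournament, and the method of freezing the limit behavior below a threshold while allowing every possible behavior elsewhere. Since we prove lower bounds, we do not need their notion of forcing. Counting gaps modulo~2, with $\max s$ as a stage of approximation, is due to Blass, Hirst and Simpson~\cite{bhs}. Counting the gaps in which a number below $\min s$ gets enumerated is the method of Carlucci et al.~\cite{cklz}. What is new here is a way to use both ends of $s$ at once, although the approximation at stage $\max s$ is unreliable near~$\max s$.

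\subsection{Definitions and notation}

We write $\NN^+ = \NN \setminus \{0\}$ and $(x,y] = \{ t \in \NN : x < t \leq y \}$. This interval is empty when $y \leq x$. A set \emph{meets} an interval if their intersection is non-empty, and \emph{misses} it otherwise. For $u \in \NN^+$, $\supp_b(u) \in \FIN$ is the set of positions of the non-zero digits of $u$ in base~$b$.

A block sequence is given, as an oracle, by the canonical indices of its blocks. We fix an enumeration $\Phi_0, \Phi_1, \dots$ of the Turing functionals, and let $Y' = \{ e : \Phi_e^Y(e)\!\downarrow \}$.

\subsection{Organization of this paper}

Section~\ref{sec:picture} explains the argument informally. Section~\ref{sec:framework} proves the two lemmas on which everything rests, one about parities and one about jumps. We apply them in Section~\ref{sec:coding} to prove Main Theorem~\ref{thm:main}. Section~\ref{sec:exact} contains the upper bounds of Main Theorem~\ref{thm:exact}, and Section~\ref{sec:mt} deals with the Milliken--Taylor theorem.

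\section{The big picture}\label{sec:picture}

This section only serves as a guide, and the later proofs do not depend on it.

\subsection{From transitivity to parity}

Given a function $V$ on $\NN$, consider the coloring of pairs
\[
 \chi(x,y) = 1 \iff V(x) \neq V(y),
\]
seen as a tournament. The Erd\H{o}s--Moser theorem ($\EM$) provides an infinite transitive subtournament. Levy Patey and Mimouni~\cite{lpm} use this tournament to recover the pigeonhole principle from~$\EM$: when $V$ takes two values, transitivity forbids the pattern $v,w,v$, so $V$ changes at most once along the solution.

We would like a similar bound when $V(x)$ is the approximation of $\emptyset'' \cap [0,m)$ after $x$ steps with oracle~$\emptyset'$. A bound on the number of changes which does not depend on $m$ is enough to compute~$\emptyset''$ from $\emptyset'$ and the solution. However, this $V$ is monotone, so for $x<y<z$ we already have
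\[
 \chi(x,z) = \max\big(\chi(x,y), \chi(y,z)\big).
\]
The tournament is transitive from the start, and $\EM$ says nothing. This is as it should be: no tournament codes a non-computable set (see~\cite{lpm}).

Finite unions impose a second law. Color a set by the parity of the sum of $\chi$ over its gaps. If inserting $y$ between $x$ and $z$ does not change the color, then
\[
 \chi(x,z) \equiv \chi(x,y) + \chi(y,z) \pmod 2.
\]
The two laws conflict exactly when $V$ changes on both sides of~$y$.

\subsection{Limit behavior below a threshold}

The coloring has to be computable, while $V$ is only $\emptyset'$-computable. It will read $m$ from $\min s$, and approximate $\emptyset'$ at stage $\max s$. This approximation need not be correct on all of~$s$, and we have no control over its errors.

Unstable tournaments raise a similar difficulty in~\cite{lpm}. There, one fixes a threshold, shrinks the reservoir so that the elements below the threshold have a limit behavior, and designs the argument to work whichever behavior comes up. In our setting the last block of a union plays the part of the reservoir. We fix a threshold $\theta$ and push the last block so far that the approximation is correct below~$\theta$. Above $\theta$, we let it be an arbitrary set.

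We then compare unions with the same first block and the same last block. They all use the same approximation, so the errors inside the last block cancel. An error may also fall in the gap just before the last block. It is harmless when this gap already contains a true change, because a gap is counted only once.

\section{Coding framework}\label{sec:framework}

\subsection{Counting gaps}

\begin{definition}
Let $E \subseteq \NN$. For $s \in \FIN$, let $\nu_E(s)$ be the number of gaps of $s$ that $E$ meets. For $s<s'$ in $\FIN$, let $\chi_E(s,s') = 1$ if $E$ meets $(\max s, \min s']$, and $\chi_E(s,s') = 0$ otherwise.
\end{definition}

If $s<s'$, the gaps of $s \cup s'$ are those of $s$, those of $s'$, and $(\max s, \min s']$. Hence
\begin{equation}\label{eq:add}
 \nu_E(s \cup s') = \nu_E(s) + \chi_E(s,s') + \nu_E(s').
\end{equation}

The pattern that our colorings will forbid consists of a change, a pause, and another change.

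\begin{definition}\label{def:interrupted}
Fix an infinite set $X = \{x_0 < x_1 < \cdots\}$ and $i,j,\theta \in \NN$. A set $E \subseteq \NN$ is \emph{$(i,j,\theta)$-interrupted along $X$} if it meets $(x_{i+2}, x_j]$, misses $(x_j, x_{j+1}]$, and meets $(x_{j+1}, \theta]$.
\end{definition}

These conditions imply $j > i+2$ and $\theta > x_{j+1}$, and they depend only on $E \cap [0,\theta]$. Accordingly, the next lemma assumes nothing about $E$ above the threshold~$\theta$.

\begin{lemma}\label{lem:parity}
Let $\vec a$ be a block sequence, let $x_u = \min a_u$ for every $u$, and let $X = \{x_0 < x_1 < \cdots\}$. Suppose that $E$ is $(i,j,\theta)$-interrupted along~$X$. Let $\ell$ be such that $x_\ell \geq \theta$, and let $b \in \FIN$ be such that $a_\ell < b$. Then:
\begin{enumerate}
\item[(1)] $\nu_E(a_i \cup a_j \cup b) = \nu_E(a_i \cup b) + 1$.
\item[(2)] The sum of the four numbers $\nu_E(a_i \cup a_u \cup a_v \cup b)$, for $u \in \{i+1, j\}$ and $v \in \{j+1, \ell\}$, is odd.
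\end{enumerate}
\end{lemma}

\begin{proof}
Note that $i < i+1 < j < j+1 < \ell$. Fix $t \in E \cap (x_{i+2}, x_j]$ and $t' \in E \cap (x_{j+1}, \theta]$. Then
\[
 \max a_i < \max a_{i+1} < t \leq \min a_j
 \quad\text{and}\quad
 \max a_j < t' \leq \min a_\ell < \min b.
\]

(1) The element $t$ witnesses $\chi_E(a_i,a_j) = \chi_E(a_i,b) = 1$, and $t'$ witnesses $\chi_E(a_j,b) = 1$. Every gap of $a_j$ is included in $(x_j,x_{j+1}]$, so $\nu_E(a_j) = 0$. By~\eqref{eq:add},
\begin{align*}
 \nu_E(a_i \cup a_j \cup b) &= \nu_E(a_i) + 2 + \nu_E(b),\\
 \nu_E(a_i \cup b) &= \nu_E(a_i) + 1 + \nu_E(b).
\end{align*}

(2) By~\eqref{eq:add},
\[
 \nu_E(a_i \cup a_u \cup a_v \cup b) = \nu_E(a_i \cup a_u) + \chi_E(a_u,a_v) + \nu_E(a_v \cup b).
\]
In the sum over the four pairs $(u,v)$, each term $\nu_E(a_i \cup a_u)$ and each term $\nu_E(a_v \cup b)$ occurs twice. The element $t$ witnesses $\chi_E(a_{i+1},a_{j+1}) = \chi_E(a_{i+1},a_\ell) = 1$, and $t'$ witnesses $\chi_E(a_j,a_\ell) = 1$. Finally, $\chi_E(a_j,a_{j+1}) = 0$, since $(\max a_j, x_{j+1}] \subseteq (x_j,x_{j+1}]$. The sum is therefore congruent to $3$ modulo~$2$.
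\end{proof}

\subsection{Rigid sets}

For $k \in \NN$ and $e \in \emptyset^{(k+1)}$, let $h_k(e)$ be the number of steps after which $\Phi_e^{\emptyset^{(k)}}(e)$ halts. The relation ``$h_k(e)$ is defined and equal to $t$'' is decidable in~$\emptyset^{(k)}$.

\begin{definition}
For $r,m \in \NN$, let
\[
 D^r_m = \{ h_k(e) : k \leq r,\ e < m,\ e \in \emptyset^{(k+1)} \}.
\]
An infinite set $X = \{x_0 < x_1 < \cdots\}$ is \emph{$r$-rigid} if there are no $i,j,\theta$ such that $D^r_{x_i}$ is $(i,j,\theta)$-interrupted along~$X$.
\end{definition}

The set $D^r_m$ has at most $(r+1)m$ elements. For fixed $r$, the relation $t \in D^r_m$ is decidable in $\emptyset^{(r)}$, uniformly in $m$ and~$t$. A rigid set computes one more jump than this. The case distinction in the proof is in the spirit of the nonspeedup theorem of Beigel, Gasarch, Gill and Owings~\cite{bggo}.

\begin{lemma}\label{lem:rigid}
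Every $r$-rigid set computes $\emptyset^{(r+1)}$.
\end{lemma}

\begin{proof}
Let $X = \{x_0 < x_1 < \cdots\}$ be $r$-rigid. We prove by induction on $k \leq r+1$ that $X$ computes $\emptyset^{(k)}$. This is clear for $k=0$. Suppose that $k \leq r$ and that $X$ computes $\emptyset^{(k)}$. To decide whether $e \in \emptyset^{(k+1)}$, it is enough to compute from $X$ a number which bounds $h_k(e)$ whenever $h_k(e)$ is defined.

Call an index $i$ \emph{late} if there is some $e' < x_i$ such that $h_k(e')$ is defined and larger than $x_{i+2}$. The set of late indices is c.e.\ in~$X$. There are two cases.

\begin{itemize}
\item Only finitely many indices are late. Fix $i_0$ larger than all of them. Given $e$, find $i \geq i_0$ with $x_i > e$. Since $i$ is not late, $x_{i+2}$ is a suitable bound.

\item Infinitely many indices are late. Given $e$, search for a late index $i$ with $x_i > e$, together with some $e' < x_i$ such that $t = h_k(e') > x_{i+2}$. Let $j_0$ be least with $x_{j_0} \geq t$, and let $N = (r+1)x_i$. We claim that $x_{j_0+N+1}$ is a suitable bound.

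The set $D = D^r_{x_i}$ has at most $N$ elements. It therefore misses one of the $N+1$ disjoint intervals $(x_j,x_{j+1}]$ with $j_0 \leq j \leq j_0+N$. Fix such a~$j$. The set $D$ meets $(x_{i+2},x_j]$, since it contains~$t$. If $D$ had an element $\theta > x_{j+1}$, it would be $(i,j,\theta)$-interrupted along $X$, against rigidity. So every element of $D$ is at most $x_{j+1} \leq x_{j_0+N+1}$. As $e < x_i$, the number $h_k(e)$ belongs to $D$ whenever it is defined. This proves the claim.
\end{itemize}
In both cases, $X$ computes $\emptyset^{(k+1)}$.
\end{proof}

\section{Coding the double jump}\label{sec:coding}

This section establishes our first theorem.

\begin{restated}{thm:main}
There is a computable $f : \NN^+ \to 2$ such that every infinite set $H$ with $f$ constant on $\FS(H)$ computes~$\emptyset''$. There is also a computable $g : \NN^+ \to 4$ such that every infinite set $H$ with $g$ constant on $\FS^{\leq 3}(H)$ computes~$\emptyset''$.
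\end{restated}

We begin with finite unions. The relation $t \in D^1_m$ is decidable in~$\emptyset'$. By the limit lemma, there is a computable $d : \NN^3 \to 2$ such that, for all $m$ and $t$, $\lim_z d(m,t,z)$ exists, and equals $1$ if and only if $t \in D^1_m$.

\begin{definition}\label{def:coloring}
Let $E(m,z) = \{ t : d(m,t,z) = 1 \}$. Define $c^* : \FIN \to 2$ by
\[
 c^*(s) = \nu_{E(\min s,\, \max s)}(s) \bmod 2.
\]
\end{definition}

This is a computable gap coloring: let $p(m,x,y,z) = 1$ if $d(m,t,z) = 1$ for some $t \in (x,y]$, and $p(m,x,y,z) = 0$ otherwise.

\begin{proposition}\label{prop:unions}
Let $\vec a$ be a block sequence. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $c^*$ is constant on $\FU^2(\vec a) \cup \FU^3(\vec a)$;
\item[(b)] $c^*$ is constant on $\FU^n(\vec a)$ for some $n \geq 4$.
\end{enumerate}
Then $\vec a$ computes $\emptyset''$.
\end{proposition}

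\begin{proof}
Let $x_u = \min a_u$ and $X = \{x_0 < x_1 < \cdots\}$. Since $\vec a$ computes $X$, by Lemma~\ref{lem:rigid} it suffices to show that $X$ is 1-rigid. Suppose it is not, and fix $i,j,\theta$ such that, for $m = x_i$, the set $D^1_m$ is $(i,j,\theta)$-interrupted along~$X$.

Fix $z_0$ such that $E(m,z) \cap [0,\theta] = D^1_m \cap [0,\theta]$ for all $z \geq z_0$, and fix $\ell$ such that $x_\ell \geq \max(\theta,z_0)$. Let $b = a_{\ell+1}$ in case~(a), and $b = a_{\ell+1} \cup \cdots \cup a_{\ell+n-3}$ in case~(b). Set $E = E(m,\max b)$.

Since $\max b \geq z_0$, the set $E$ agrees with $D^1_m$ on $[0,\theta]$. It is thus $(i,j,\theta)$-interrupted along $X$, and Lemma~\ref{lem:parity} applies. Every union $s$ occurring in that lemma has minimum $m$ and maximum $\max b$, so $c^*(s) = \nu_E(s) \bmod 2$.

In case~(a), Lemma~\ref{lem:parity}(1) gives $c^*(a_i \cup a_j \cup b) \neq c^*(a_i \cup b)$, although both sets belong to $\FU^2(\vec a) \cup \FU^3(\vec a)$. In case~(b), the four unions of Lemma~\ref{lem:parity}(2) belong to $\FU^n(\vec a)$. They have the same color, so the sum of their colors is even, whereas the lemma says that it is odd. Both cases are contradictory.
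\end{proof}

It remains to pass from unions to sums. Both translations below are standard; for the second, see~\cite{djsw,cklz}.

\begin{proof}[Proof of Main Theorem~\ref{thm:main}]
Let $f(u) = c^*(\supp_2(u))$, and suppose that $H$ is infinite and $f$ is constant on $\FS(H)$. We compute from $H$ non-empty finite subsets $F_0 < F_1 < \cdots$ of $H$ whose sums $u_0,u_1,\dots$ satisfy $\supp_2(u_k) < \supp_2(u_{k+1})$.

Let $F_0 = \{\min H\}$. Given $F_k$, let $N = 1 + \max \supp_2(u_k)$, and list the first $2^N$ elements of $H$ above $\max F_k$. Among the $2^N+1$ partial sums of this list, two are congruent modulo $2^N$. So some non-empty segment of the list has a sum divisible by $2^N$, and we take the first such segment as $F_{k+1}$.

The sets $a_k = \supp_2(u_k)$ form an $H$-computable block sequence. Every element of $\FU(\vec a)$ is the binary support of an element of $\FS(H)$. Hence $c^*$ is constant on $\FU(\vec a)$, and $H$ computes $\emptyset''$ by Proposition~\ref{prop:unions}.

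For the second statement, let $\delta(u) \in \{1,2\}$ be the lowest non-zero digit of $u$ in base~3, and let $g(u) = (\delta(u), c^*(\supp_3(u)))$. This coloring has four colors. Suppose that $H$ is infinite and $g$ is constant on $\FS^{\leq 3}(H)$.

If two distinct elements $u,v$ of $H$ had $\min \supp_3(u) = \min \supp_3(v)$, then $\delta(u+v) = 2\delta(u) \bmod 3 \neq \delta(u)$, which is impossible. So $u \mapsto \min \supp_3(u)$ is injective on~$H$. We can therefore compute from $H$ a sequence $u_0, u_1, \dots$ of its elements such that the sets $a_k = \supp_3(u_k)$ form a block sequence. No carry occurs when adding distinct $u_k$'s, so $c^*$ is constant on $\FU^2(\vec a) \cup \FU^3(\vec a)$. Proposition~\ref{prop:unions} applies again.
\end{proof}

The lower bound carries over to the Auslander--Ellis theorem. A sequence $Q \in 2^\NN$ is \emph{uniformly recurrent} if each of its initial segments occurs in every sufficiently long segment of~$Q$. It is \emph{proximal} to $P \in 2^\NN$ if $P$ and $Q$ agree on arbitrarily long intervals. For the shift, the Auslander--Ellis theorem says that every $P$ is proximal to some uniformly recurrent~$Q$. The proof below is the usual derivation of $\HT$ from this theorem (see~\cite{furstenberg,bhs}).

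\begin{corollary}
There is a computable $P \in 2^\NN$ such that every uniformly recurrent sequence proximal to $P$ computes~$\emptyset''$.
\end{corollary}

\begin{proof}
Let $P(0)=0$ and $P(u) = f(u)$ for $u \geq 1$, where $f$ is given by Main Theorem~\ref{thm:main}. Let $Q$ be uniformly recurrent and proximal to~$P$. For every $N$, a long enough interval on which $P$ and $Q$ agree contains an occurrence of $Q(0)\cdots Q(N)$ starting beyond~$N$. So $Q$ can find some $u > N$ such that $P(u+v) = Q(u+v) = Q(v)$ for all $v \leq N$.

Define $u_k$ in this way from $N = u_0 + \cdots + u_{k-1}$, starting with $N=0$. By induction on the largest summand, $P(w) = Q(w) = Q(0)$ for every $w \in \FS(\{u_0,u_1,\dots\})$. The $Q$-computable set $\{u_0 < u_1 < \cdots\}$ therefore computes~$\emptyset''$.
\end{proof}

\section{Exact bounds}\label{sec:exact}

We turn to the characterization announced in the introduction.

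\begin{restated}{thm:exact}
For every set $C$, the following are equivalent.
\begin{enumerate}
\item[(1)] $C \leq_T \emptyset''$.
\item[(2)] There is a computable gap coloring $c$ such that every block sequence $\vec a$ with $c$ constant on $\FU(\vec a)$ computes~$C$.
\item[(3)] There is a computable finite coloring $c$ of $\FIN$ such that every block sequence $\vec a$ with $c$ constant on $\FU^4(\vec a)$ computes~$C$.
\end{enumerate}
\end{restated}

The upper bounds come from the following theorem on Ramsey's theorem for $n$-tuples.

\begin{theorem}[Cholak, Jockusch and Slaman~{\cite[Section~12]{cjs}}]\label{thm:cjs}
Let $n \geq 2$ and $C \not\leq_T \emptyset^{(n-2)}$. Every computable finite coloring of the $n$-element subsets of $\NN$ has an infinite homogeneous set which does not compute~$C$.
\end{theorem}

\begin{proof}[Proof of Main Theorem~\ref{thm:exact}]
By Proposition~\ref{prop:unions}, the coloring $c^*$ witnesses that (1) implies both (2) and~(3). Suppose now that $C \not\leq_T \emptyset''$. We show that (2) and (3) fail.

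Let $c$ be a computable finite coloring of $\FIN$. Apply Theorem~\ref{thm:cjs} to the restriction of $c$ to 4-element sets. The singletons of the homogeneous set form a block sequence $\vec a$ which does not compute $C$, and $c$ is constant on $\FU^4(\vec a)$. So (3) fails.

Let $c : \FIN \to k$ be a computable gap coloring, given by $p : \NN^4 \to k$. Color each set $\{m<x<y<z\}$ by the triple
\[
 \big(\, p(m,m,x,z),\ p(m,x,y,z),\ p(m,y,z,z) \,\big).
\]
By Theorem~\ref{thm:cjs}, there is an infinite set $X$ which does not compute $C$ and is homogeneous for some color $(\alpha,\beta,\gamma)$. Let $s \subseteq X$ be finite with $|s| \geq 4$. In the sum defining $c(s)$, the first gap contributes $\alpha$, the last gap contributes $\gamma$, and each of the $|s|-3$ other gaps contributes~$\beta$. Thus
\[
 c(s) \equiv \alpha + (|s|-3)\beta + \gamma \pmod k.
\]
Cut $X$ into consecutive blocks of size $4k$. The resulting block sequence $\vec a$ is $X$-computable, and every $s \in \FU(\vec a)$ has color $\alpha - 3\beta + \gamma \bmod k$. So (2) fails.
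\end{proof}

The number four in (3) cannot be lowered. Indeed, the argument with singletons, applied with $n=3$, shows that unions of exactly three blocks code only $\Delta^0_2$ sets. By (2), any further improvement of Main Theorem~\ref{thm:main} requires a coloring which is not a gap coloring.

\begin{question}
Does some computable instance of $\HT$ code a set which is not computable from~$\emptyset''$?
\end{question}

\section{The Milliken--Taylor theorem}\label{sec:mt}

In a coloring of tuples, the endpoints of the later coordinates can serve as further stages of approximation. This gives our last theorem.

\begin{restated}{thm:mt}
Fix $n \geq 1$. There is a computable 2-coloring of the $n$-tuples $s_1 < \cdots < s_n$ of elements of $\FIN$ such that every block sequence $\vec a$ for which all such tuples from $\FU(\vec a)$ have the same color computes~$\emptyset^{(2n)}$.
\end{restated}

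\begin{proof}
Let $r = 2n-1$, and let $d_0(m,t) = 1$ if $t \in D^r_m$, and $d_0(m,t) = 0$ otherwise. Applying the limit lemma $r$ times, we obtain $\{0,1\}$-valued functions $d_1, \dots, d_r$ such that $d_k$ is computable in $\emptyset^{(r-k)}$ and
\[
 d_{k-1}(m,t,z_1,\dots,z_{k-1}) = \lim_{z_k} d_k(m,t,z_1,\dots,z_k)
 \qquad (1 \leq k \leq r).
\]
In particular, $d_r$ is computable. Give the tuple $s_1 < \cdots < s_n$ the color $\nu_E(s_1) \bmod 2$, where $E$ is the set of all $t$ such that
\[
 d_r(\min s_1,\, t,\, \max s_1,\, \min s_2,\, \max s_2,\, \dots,\, \min s_n,\, \max s_n) = 1.
\]
This coloring is computable.

Let $\vec a$ be a block sequence as in the statement, let $x_u = \min a_u$, and let $X = \{x_0 < x_1 < \cdots\}$. By Lemma~\ref{lem:rigid}, it suffices to show that $X$ is $r$-rigid. Suppose that for some $i,j,\theta$ and $m = x_i$, the set $D^r_m$ is $(i,j,\theta)$-interrupted along~$X$. Fix $\ell$ with $x_\ell \geq \theta$.

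We choose blocks $b_1 < \cdots < b_r$ of $\vec a$, all after $a_\ell$, one at a time. Write $z_k = \max b_k$ for odd $k$, and $z_k = \min b_k$ for even~$k$. At step $k$, take $b_k$ so far out that
\[
 d_k(m,t,z_1,\dots,z_k) = d_{k-1}(m,t,z_1,\dots,z_{k-1})
 \qquad\text{for all } t \leq \theta.
\]
The set $E = \{ t : d_r(m,t,z_1,\dots,z_r) = 1 \}$ then agrees with $D^r_m$ on $[0,\theta]$, so it is $(i,j,\theta)$-interrupted along~$X$.

For $2 \leq q \leq n$, let $s_q = b_{2q-2} \cup b_{2q-1}$, so that $\min s_q = z_{2q-2}$ and $\max s_q = z_{2q-1}$. Consider the two tuples
\[
 (a_i \cup b_1,\, s_2, \dots, s_n)
 \qquad\text{and}\qquad
 (a_i \cup a_j \cup b_1,\, s_2, \dots, s_n).
\]
Both come from $\FU(\vec a)$, and the color of each is computed with this same set~$E$. By Lemma~\ref{lem:parity}(1), their colors differ. This contradicts the choice of~$\vec a$.
\end{proof}

\end{document}
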